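\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title[Splitting assembly maps]{On the splitting of assembly maps for subgroups of virtually connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\Fin}{{\mathcal{F}in}}
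\newcommand{\VCyc}{{\mathcal{V}cyc}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $G$ be an arbitrary subgroup of a virtually connected Lie group. We show that the assembly map for any family of subgroups of $G$, in algebraic $K$-theory or in any other finitary localizing invariant, splits once an explicit set of primes is inverted. For the family of finite subgroups this set is empty. If $G$ is torsion-free, the set is optimal for every family.
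\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a discrete group and $\mcF$ a family of subgroups of $G$. For an additive $G$-category $\mcA$, the constructions of Davis and L\"uck \cite{DL} and Bartels and Reich \cite{BR} provide the assembly map
\[\alpha_\mcF\colon H_n^G(E_\mcF G;\bbK_\mcA)\to K_n(\mcA[G]).\]
More generally, let $\mcC$ be a small idempotent complete stable $\infty$-category with $G$-action. Let $E$ be a finitary localizing invariant with values in a presentable stable $\infty$-category, see Blumberg, Gepner and Tabuada \cite{BGT}. Then there is an assembly map
\[\alpha_\mcF\colon\colim_{G/K\in Or_\mcF G}E(\mcC_{hK})\to E(\mcC_{hG}).\]
For non-connective $K$-theory and suitable $\mcC$ this specializes to the first map and to the assembly map in $A$-theory, see Bunke, Cisinski, Kasprowski and Winges \cite[Section~1.1]{BCKW}. We ask for which families $\alpha_\mcF$ is split injective.

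Most earlier work concerns the family $\Fin$ of finite subgroups. Kasprowski \cite[Theorem~1.1]{KasLie} split $\alpha_\Fin$ with additive coefficients when $G$ is a finitely generated subgroup of a virtually connected Lie group and has a finite-dimensional model for $E_\Fin G$. Under the same two finiteness conditions this was extended to linear groups over commutative rings in \cite{KasLin}, to an axiomatic class of functors by Bunke, Engel, Kasprowski and Winges \cite{BEKW}, and to the $K$-theory of $\infty$-categories in \cite{BCKW}. Bunke and D\"unzinger \cite{BD} construct splittings in equivariant localizing motives from actions on trees. The relative assembly map from $\Fin$ to the family $\VCyc$ of virtually cyclic subgroups splits in $K$-theory by Bartels \cite{Bar}, see also L\"uck and Steimle \cite{LS}. The Farrell--Jones conjecture predicts that $\alpha_\VCyc$ is an equivalence. Bunke, Kasprowski and Winges \cite{BKW} treat it for localizing invariants, among others for lattices and for subgroups of $GL_n(\bbQ)$.

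We remove both finiteness conditions from the theorem of \cite{KasLie} and allow every family and every invariant. Call a prime $p$ \emph{critical} for $\mcF$ if some (finite or infinite) virtually cyclic subgroup $V\notin\mcF$ has a normal subgroup of index $p$ which belongs to $\mcF$.

\begin{thm}\label{thm:main}
Let $G$ be a subgroup of a virtually connected Lie group, $\mcF$ a family of subgroups of $G$ and $\Pi$ the set of its critical primes. Then for every finitary localizing invariant $E$ the assembly map
\[\colim_{G/K\in Or_\mcF G}E(\mcC_{hK})[\Pi^{-1}]\to E(\mcC_{hG})[\Pi^{-1}]\]
has a left inverse which is natural in $\mcC$.
\end{thm}

Here $G$ carries the discrete topology. It may, for example, be all of $GL_n(\bbC)$.

\begin{cor}
Let $G$ be a subgroup of a virtually connected Lie group. Then $\alpha_\mcF$ is rationally split injective for every family $\mcF$. It is split injective if $\mcF$ is closed under passage to overgroups of finite index, in particular if $\mcF=\Fin$.
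\end{cor}

The critical primes are an obstruction already for the $K$-theory of rings.

\begin{thm}\label{thm:sharp}
Let $G$ be any group. Suppose that a cyclic subgroup $C\notin\mcF$ has a subgroup of prime index $p$ which belongs to $\mcF$. Then there are an additive $G$-category $\mcA$ and an integer $n$ such that
$H_n^G(E_\mcF G;\bbK_\mcA)_{(p)}\to K_n(\mcA[G])_{(p)}$
is not injective.
\end{thm}

Torsion-free virtually cyclic groups are cyclic. So for torsion-free groups the two theorems answer our question completely.

\begin{cor}
Let $G$ be a torsion-free subgroup of a virtually connected Lie group, $\mcF$ a family and $\Sigma$ a possibly empty set of primes. The following are equivalent.
\begin{enumerate}
\item The map $\alpha_\mcF[\Sigma^{-1}]$ is split injective for all $E$ and $\mcC$.
\item It is injective on $K$-groups for all additive $G$-categories.
\item If $g\in G$ and $\langle g^p\rangle\in\mcF$ for a prime $p\notin\Sigma$, then $\langle g\rangle\in\mcF$.
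\end{enumerate}
\end{cor}

For groups with torsion we do not determine the optimal set of primes for every family. We also do not treat $L$-theory.

The main step, Theorem~\ref{thm:res}, holds for all groups. It says that a class in the cofiber of $\alpha_\mcF$ vanishes on restriction to any $G$-set whose stabilizers look like members of $\mcF$ on a large finite subset of $G$. We use it twice. In Section~\ref{sec:lie} it gives the Farrell--Jones conjecture for subgroups of virtually connected Lie groups. In Section~\ref{sec:proof} it shows that there are no non-zero natural transformations from the cofiber of $\alpha_\mcF[\Pi^{-1}]$ to shifts of its source. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}.

Several ideas are borrowed. Transferring to a flow space goes back to Farrell and Jones \cite{FJ} and, up to homotopy, to Bartels and L\"uck \cite{BL}. Our controlled categories are modelled on those of \cite{BCKW}, and Mayer--Vietoris arguments over sequences of spaces appear in Ramras, Tessera and Yu \cite{RTY}. Section~\ref{sec:ties} uses the random shifts of Miller, Peng and Xu \cite{MPX} and markers in the spirit of Lindenstrauss \cite{Lin}. It was motivated by width inequalities as in Papasoglu \cite{Pap} and by the recent proof of the Bass conjecture \cite{OAI}, although no result from these two papers is used. Induction over finite quotients is the method of Farrell and Hsiang \cite{FH}, which Winges \cite{Win} combined with Oliver's theorem.

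\section{Inheritance properties}\label{sec:inh}
Let $\Cat$ be the $\infty$-category of small idempotent complete stable $\infty$-categories. Its tensor unit $\one$ is the category of finite spectra. Verdier quotients are always idempotent completed. From now on a \emph{$G$-category} is an object of $\Cat_G:=\mathrm{Fun}(BG,\Cat)$. For $K\leq G$ the restriction $\Res_K\colon\Cat_G\to\Cat_K$ has a left adjoint $\Ind_K$, and $\mcC\otimes\Ind_K\mcD\simeq\Ind_K(\Res_K\mcC\otimes\mcD)$. For a $G$-set $S$ we put $\mcC[S]:=\bigoplus_S\mcC$ and $\one^S:=\prod_S\one$.

A \emph{$G$-theory} is a functor $H$ from $\Cat_G$ to a compactly generated stable $\infty$-category $\mcM$ which preserves the zero object and filtered colimits, and which sends $\mcC'\to\mcC\to\mcC/\mcC'$ to a cofiber sequence for every invariant thick subcategory $\mcC'$. Such a functor preserves direct sums. By the usual argument with the arrow category, it is additive on cofiber sequences of equivariant functors. The $G$-theories with values in $\mcM$ form a cocomplete stable $\infty$-category, whose mapping spectra we denote by $\nat$. The main example is $H(\mcC)=E(\mcC_{hG})$ for a finitary localizing invariant $E$ with values in $\mcM$. Here one uses that $(-)_{hG}$ preserves colimits and fully faithful functors.

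Put $H_S:=H(-[S])$, so that $H_{G/K}\simeq H\Ind_K\Res_K$. Extending from orbits by colimits defines a $G$-theory $H_X$ for every $G$-CW complex $X$. We have
\begin{equation}\label{eq:ind}
(H_X)_{X'}\simeq H_{X\times X'},\qquad H_X\Ind_K\simeq (H\Ind_K)_{\Res_K X}.
\end{equation}
We write $H_\mcF$ for $H_{E_\mcF G}$. In the main example $H_\mcF\to H$ is the assembly map.

Call $H$ \emph{$\mcF$-acyclic} if $H\Ind_K=0$ for all $K\in\mcF$. By \eqref{eq:ind} the cofiber of $H_\mcF\to H$ is always $\mcF$-acyclic. If $H$ is $\mcF$-acyclic, then so is the spectrum-valued theory $\map(c,H(\mcC\otimes-))$ for every compact $c\in\mcM$ and every $\mcC$. We say that $\mcF$ \emph{generates} if $H(\one)=0$ for every spectrum-valued $\mcF$-acyclic $G$-theory. In this case all $\mcF$-acyclic theories vanish, and hence $H_\mcF\simeq H$ for every $G$-theory $H$. We call $G$ an \emph{FJ-group} if $\VCyc$ generates. Compare the formulation of the Farrell--Jones conjecture by Efimov \cite{Efi}.

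\begin{lemma}\label{lem:inh}
Each of the following implies that $G$ is an FJ-group.
\begin{enumerate}
\item Some generating family consists of FJ-groups.
\item All finitely generated subgroups of $G$ are FJ-groups.
\item There is a surjection $\phi$ from $G$ onto an FJ-group such that the preimages of all virtually cyclic subgroups are FJ-groups.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be $\VCyc$-acyclic. Then $H\Ind_K=0$ for every FJ-group $K\leq G$, which proves (1). For (2) note that $\one$ is the filtered colimit of the $\one[G/K]$ with $K$ finitely generated. In case (3) the theory $H\circ\phi^*$ is $\VCyc$-acyclic, so it vanishes on $\one$.
\end{proof}

\section{A bound on the number of ties}\label{sec:ties}
Fix a closed Riemannian manifold $M$. For a covering $M'\to M$ let $\Lip(M')$ be the space of $1$-Lipschitz paths $\gamma\colon[0,\infty)\to M'$ with the compact-open topology. It is metrizable, and evaluation at $0$ is proper. It carries the semiflow $\sigma_t\gamma=\gamma(t+\cdot)$. A continuous function $\psi$ on a space with a semiflow is \emph{slow} if $|\psi(\sigma_ty)-\psi(y)|\leq t$ for all $y$ and $t$. A set $U\subseteq\Lip(M')$ is \emph{$R$-confined} if $\gamma([0,t])$ has diameter at most $R$ whenever $\sigma_{[0,t]}\gamma\subseteq U$.

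\begin{prop}\label{prop:cover}
For every $n\geq1$ there is $k$ such that for every $m\geq 1$ there is $R$ with the following property. For every covering $M'\to M$ there are slow functions
\[\psi_0,\psi_1,\chi_0,\ldots,\chi_k\colon\Lip(M')\to[0,\infty)\]
with $\min_i\psi_i=0=\min_j\chi_j$ everywhere, such that every set $\{\psi_i<n\}\cap\{\chi_j<m\}$ is $R$-confined.
\end{prop}

We may assume that $M'$ is connected. Let $\Gamma\subseteq M'$ be a maximal $1$-separated set. By volume comparison there is $\Delta\geq2$, depending only on $M$, such that a closed ball of radius $r\geq1$ contains at most $\Delta^r$ points of $\Gamma$. The next lemma lets the points of $\Gamma$ compete for a path in such a way that few of them are close to winning. When a path $\gamma$ is understood, we write $a(t)$ for $a(\sigma_t\gamma)$.

\begin{lemma}\label{lem:ties}
Let $\delta>0$. For every sufficiently large integer $L$ there is $L^*$, independent of $M'$, and there are continuous functions $a_v\colon\Lip(M')\to[0,1]$, $v\in\Gamma$, such that the following holds for every $\gamma$. How large $L$ has to be depends only on $\delta$ and $M$.
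\begin{enumerate}
\item On each interval of length $L$ all but at most $\delta L$ of the functions $a_v(t)$ vanish identically.
\item Each interval of length $L^*$ contains a $t$ with $a_v(t)=1$ for some $v$.
\item If $a_v(t)>0$, then $d(v,\gamma(t))\leq5L$.
\end{enumerate}
\end{lemma}

We need two facts from probability. First, let $d_v$ be finitely many real numbers and $\xi_v$ independent exponential variables of rate $\beta$. Then the probability that more than $j$ of the numbers $\xi_v-d_v$ lie within $\tau$ of their maximum is at most
\begin{equation}\label{eq:exp}
(1-e^{-\beta\tau})^j,
\end{equation}
see Elkin and Neiman \cite[Lemma~1]{EN}. Second, consider finitely many events of probability at most $P$, each determined by some of a set of independent variables. If each event shares variables with at most $N$ events, itself included, and $ePN\leq1$, then all events can be avoided. This is the Lov\'asz local lemma \cite[Corollary~5.1.2]{AS}.

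\begin{proof}[Proof of Lemma~\ref{lem:ties}]
Put $\beta:=60\log\Delta$ and choose $0<\eta\leq1$ with $(3\beta\eta)^{\delta/2}\leq e^{-\beta}$. Let $(\pi_w)_{w\in\Gamma}$ be a partition of unity subordinate to the open unit balls. For a path $\gamma$ define
\[h^\gamma_t(v):=\frac1L\int_t^{t+L}\sum_w\pi_w(\gamma(s))\,d(v,w)\,ds.\]
A \emph{chain} is a sequence $\omega=(\omega_0,\ldots,\omega_{2L-1})$ in $\Gamma$ with steps of length at most $4$. For $t\in[0,L]$ define $h^\omega_t(v):=\frac1L\int_t^{t+L}d(v,\omega_{\lfloor s\rfloor})\,ds$. Given $\xi\in[0,L]^\Gamma$, the \emph{score} of $v$ for a path or a chain is $\xi_v-\min_{t\in[0,L]}h_t(v)$. Let $N_\tau(\gamma)$, respectively $N_\tau(\omega)$, be the set of points whose score differs from the maximal score by less than $\tau$.

\emph{Step 1. There is $\xi\in[0,L]^\Gamma$ such that for all chains}
\begin{equation}\label{eq:good}
|N_{13}(\omega)|\leq L^2,\qquad |N_{3\eta}(\omega)|\leq\delta L.
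\end{equation}
For $\xi\in[0,L]^\Gamma$ the point $\omega_0$ has score at least $-4L$, and points at distance more than $25L$ from $\omega_0$ have score at most $-16L$. So we may compute \eqref{eq:good} using only the points within $25L$ of $\omega_0$. With this convention let the $\xi_v$ be independent and exponential of rate $\beta$. The bad events are $\xi_v>L$, one for each $v$, and the failure of \eqref{eq:good}, one for each $\omega$. By \eqref{eq:exp}, for large $L$ each has probability at most $2e^{-\beta L}=2\Delta^{-60L}$. At most $\Delta^{8L}$ chains start at a given point. Hence each event shares variables with at most $\Delta^{50L}(\Delta^{8L}+1)\leq\Delta^{59L}$ events. By the local lemma any finitely many bad events can be avoided. Condition \eqref{eq:good} is closed in $\xi$, so compactness of $[0,L]^\Gamma$ gives the claim. Fix such a $\xi$.

\emph{Step 2. For all paths $|N_\eta(\gamma)|\leq\delta L$.}
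Choose the $\omega_i$ independently, with $\omega_i=w$ having probability $\int_i^{i+1}\pi_w(\gamma(s))\,ds$. Then $d(\omega_i,\gamma(s))\leq 2$ for $s\in[i,i+1]$. So every outcome $\omega$ is a chain, and the integrands of $h^\omega$ and $h^\gamma$ differ by at most $3$. Therefore $N_7(\gamma)\subseteq N_{13}(\omega)$, which gives $|N_7(\gamma)|\leq L^2$. Also, every point of maximal score for $\omega$ lies in $N_7(\gamma)$.

The difference $h_t^\omega(v)-h_t^\gamma(v)$ is $6/L$-Lipschitz in $t$. For integral $t$ it is the mean of $L$ independent centered variables bounded by $3$. By Hoeffding's inequality its absolute value exceeds $\eta/2$ with probability at most $2e^{-L\eta^2/72}$. For large $L$ we have $2L^2(L+1)e^{-L\eta^2/72}<1$ and $6/L\leq\eta/2$. So for some outcome $\omega$ the two scores differ by at most $\eta$ on all of $N_7(\gamma)$. For this outcome $N_\eta(\gamma)\subseteq N_{3\eta}(\omega)$.

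\emph{Step 3.} Put $q_v(t):=\xi_v-h^\gamma_t(v)$ and $q(t):=\max_vq_v(t)$. Since $|h_t^\gamma(v)-d(v,\gamma(t))|\leq L+1$, we have $-L-2\leq q\leq L$. Choose a continuous $\varphi\colon[0,\infty)\to[0,1]$ which is $1$ on $[0,\eta/2]$ and $0$ on $[\eta,\infty)$, and define
\[a_v(\gamma):=\varphi\Big(\max_{0\leq t\leq2L}q(t)-q_v(L)\Big).\]
If $a_v(t)>0$ for some $t\in[0,L]$, then $q_v(t+L)>\max_{[L,2L]}q-\eta$, so $v\in N_\eta(\sigma_L\gamma)$. This proves (1). If $t\geq L$ and no $a_v(t)$ equals $1$, there is $t'$ with $|t'-t|\leq L$ and $q(t'+L)>q(t+L)+\eta/2$. This can be repeated at most $(4L+4)/\eta$ times. Starting from the middle of an interval, we obtain (2) with $L^*:=2L(4L+4)/\eta+2L$. Finally, $a_v(\gamma)>0$ implies $h^\gamma_L(v)\leq2L+3$, and hence $d(v,\gamma(0))\leq4L+4\leq5L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Apply Lemma~\ref{lem:ties} with $\delta=1/(10n)$ and $L>20n$. Put
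\[k:=\lfloor2\delta L\rfloor,\quad\tau:=L^*+2m(k+1),\quad T:=6L+4\tau,\quad R:=10L+T.\]
Note that $k$ does not depend on $m$. Let $b_v:=\min(1,2a_v)$. Call $t\geq0$ a \emph{mark} of $\gamma$ if there are $v\in\Gamma$ and $s\in[t+2L,t+3L]$ such that
\begin{itemize}
\item $b_v(s)\geq1/2$,
\item $s$ maximizes the function $s'\mapsto s'+Tb_v(s')$ on $[s-2L,s+2L]$, and
\item $t\equiv s+Tb_v(s)$ modulo $L$.
\end{itemize}
There is a closed set $Z\subseteq\Lip(M')$ such that $t$ is a mark if and only if $\sigma_t\gamma\in Z$.

\emph{Marks are sparse.} Suppose that two marks in $[0,L)$ are witnessed by the same $v$. The two values of $s$ differ by at most $2L$. So the two maxima agree, and the marks are equal. By Lemma~\ref{lem:ties}(1) there are thus at most $2\delta L$ marks in $[0,L)$. As $L/(2\delta L+1)>4n$, some closed interval $I\subseteq[0,L]$ of length $4n$ contains no mark.

Choose a continuous $d_Z\geq0$ on $\Lip(M')$ with zero set $Z$. The function $\kappa(\gamma):=\max_I\min_{t\in I}d_Z(\sigma_t\gamma)$, where $I$ runs over the closed subintervals of $[0,L]$ of length $4n$, is continuous and positive. The set
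\[Z':=\{\sigma_t\gamma\mid t\in[0,L],\ d_Z(\sigma_t\gamma)\geq\kappa(\gamma)\}\]
is disjoint from $Z$. It is closed because $(t,\gamma)\mapsto\sigma_t\gamma$ is proper for $t\in[0,L]$. Choose a continuous $\rho\geq0$ which is $0$ on $Z$ and $2n$ on $Z'$, and put
\[\psi(\gamma):=\min\Big(2n,\ \min_{t\geq0}\big(|t-2n|+\rho(\sigma_t\gamma)\big)\Big).\]
This function is slow. It vanishes if $2n$ is a mark, and along every orbit it takes the value $2n$ within time $L$. Let $\psi_0:=\max(0,\psi-n)$ and $\psi_1:=\max(0,n-\psi)$. Then $\{\psi_0<n\}$ is $L$-confined and $\{\psi_1<n\}=\{\psi>0\}$.

\emph{If $\gamma$ has no mark in $[0,T]$, then at most $k$ of the $a_v$ reach the value $1/2$ on $[3L,T/2]$.} Let $a_v(s_0)\geq1/2$ with $s_0\in[3L,T/2]$. By Lemma~\ref{lem:ties}(1) it suffices to show that $a_v$ does not vanish identically on $[T/2,T/2+2L]$. Suppose it does, and let $s$ maximize $s'+Tb_v(s')$ on $[0,T/2+2L]$. The maximum is at least $s_0+T$. Hence $s\geq3L$ and $b_v(s)\geq1/2$, and so $s<T/2$. Then a suitable $t\in[s-3L,s-2L]$ is a mark, a contradiction.

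Now consider the slow functions
\[c_v(\gamma):=\max\Big(0,\ \max_{t\geq0}\big(\tau(2a_v(t)-1)-|t-3L-\tau|\big)\Big).\]
If $c_v(\gamma)>0$, then $a_v$ exceeds $1/2$ somewhere on $[3L,T/2]$, and so $d(v,\gamma(0))\leq R/2$. Let $c^{1}\geq c^{2}\geq\ldots$ be the values $c_v$ in decreasing order, continued by zeros. Each $c^j$ is slow, and $c^1\geq\tau-L^*=2m(k+1)$ by Lemma~\ref{lem:ties}(2). Put $g_0:=c^{k+1}$ and $g_j:=c^j-c^{j+1}$ for $1\leq j\leq k$. These add up to $c^1$, so at every point one of them is at least $2m$. Hence the slow functions $\chi_j:=\max(0,m-g_j/2)$ have minimum $0$. Moreover $\{\chi_j<m\}=\{g_j>0\}$.

Let $j\geq1$. Along an orbit segment in $\{g_j>0\}$ the set of the $j$ points with the largest values $c_v$ is constant, and these values are positive. So $\{g_j>0\}$ is $R$-confined. Finally, suppose that $\sigma_{[0,2n+T]}\gamma\subseteq\{\psi>0\}$. Then $\sigma_{2n}\gamma$ has no mark in $[0,T]$, and so $g_0(\sigma_{2n}\gamma)=0$. Thus orbit segments in $\{\psi>0\}\cap\{g_0>0\}$ have length less than $2n+T\leq R$.
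\end{proof}

\section{Controlled categories}\label{sec:control}
Let $M\subseteq\bbR^e$ be a closed submanifold with the induced Riemannian metric, and let $\tM\to M$ be a principal $G$-bundle. We parametrize paths in $\tM$ by a convex set. Let $\mcW$ be the unit ball of $L^\infty([0,\infty),\bbR^e)$ with the weak-$*$ topology. It is compact and metrizable. For $z\in\tM$ and $u\in\mcW$ let $\gamma_{z,u}$ be the path starting at $z$ whose velocity at time $t$ is the tangential part of $u(t)$. This path is $1$-Lipschitz. The differential equation is linear in $u$, so by the Arzel\`a--Ascoli theorem and uniqueness of solutions $\gamma_{z,u}$ depends continuously on $(z,u)$. We obtain a continuous equivariant semiflow
\[\sigma_t(z,u):=(\gamma_{z,u}(t),u(t+\cdot))\]
on $\tM\times\mcW$. It is the control flow of Colonius and Kliemann \cite{CK}. Solving the equation backwards shows that $\sigma_t$ is a homeomorphism followed by the projection which forgets $u|_{[0,t]}$. In particular $\sigma_t$ is open.

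Let $(S_\lambda)_{\lambda\in\Lambda}$ be $G$-sets. Put
\[Y_\lambda:=S_\lambda\times\tM\times\mcW,\qquad Y:=\coprod_{\lambda}Y_\lambda,\qquad M_\lambda:=G\backslash(S_\lambda\times\tM).\]
Then $M_\lambda$ covers $M$, and there is a continuous $G$-invariant map $Y_\lambda\to\Lip(M_\lambda)$ which commutes with the semiflows.

Fix $0<\epsilon<1$ below the injectivity radius of $M$. A non-empty open set $V\subseteq\tM$ is \emph{small} if it has diameter less than $\epsilon$ and contains the minimizing geodesic between any two of its points. A \emph{box} is a set $\{s\}\times V\times W\subseteq Y$ with $V$ small and $W\subseteq\mcW$ non-empty, open and convex. Boxes are contractible, form a basis and are closed under non-empty finite intersections. A subset of $Y$ is \emph{bounded} if its part in each $Y_\lambda$ has relatively compact image in $\tM$. It is \emph{tame} if it is bounded and meets each slice $\{s\}\times\tM\times\mcW$ in a finite union of boxes. Compactness in each slice shows:
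\begin{itemize}
\item[$(*)$] If a closed bounded set is covered by open sets $O_0,\ldots,O_k$, then it is covered by tame sets $A_j$ with $\overline{A_j}\subseteq O_j$.
\end{itemize}

Let $C\subseteq Y$ be closed and $G$-invariant. For $X\subseteq Y$ let $\theta_CX$ be the union of $X$ and of all points joined to a point of $X$, in either direction, by an orbit segment in $C$ of length at most $1$. The operator $\theta_C$ preserves closed bounded sets. For an open invariant $U\subseteq Y$ let $\Theta(U)$ be the directed set of all powers $\theta_C^r$ with $C\subseteq U$.

Let $\mcE$ be the $\infty$-category of functors from the poset of all subsets of $Y$ to spectra. Let $\mcQ(U)$ be its Verdier quotient, formed in a larger universe, by the cofibers of the canonical maps $F\to F\theta$ with $F\in\mcE$ and $\theta\in\Theta(U)$. Then
\begin{equation}\label{eq:hom}
\map_{\mcQ(U)}(F,F')\simeq\colim_{\theta\in\Theta(U)}\map_\mcE(F,F'\theta).
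\end{equation}
Indeed, it suffices to see that the right hand side, as a functor of $F$, inverts the maps $F\to F\theta'$. An inverse on homotopy groups is given by $f\mapsto f\theta'$.

For $A\subseteq Y$ define $F_A\in\mcE$ by $F_A(X):=\Sigma^\infty_+\mathrm{Sing}(A\cap X)$. Let $\mcB(Y,U)\subseteq\mcQ(U)$ be the thick subcategory generated by the $F_A$ with $A$ tame. It is small by \eqref{eq:hom}, and the action on $Y$ makes it a $G$-category. It is functorial under enlarging $U$ and under restriction to subsets of $\Lambda$. We keep the letter $U$ after such a restriction.

An \emph{ideal} for $U$ is a collection $\mcY$ of tame sets which is closed under finite unions and tame subsets, such that $\theta A$ is contained in a member of $\mcY$ for all $A\in\mcY$ and $\theta\in\Theta(U)$. Let $\mcB_\mcY\subseteq\mcB(Y,U)$ be the thick subcategory generated by the $F_A$ with $A\in\mcY$. The ideals form a distributive lattice, in which $\mcY_0\vee\mcY_1$ consists of the unions $A_0\cup A_1$ with $A_j\in\mcY_j$. Below, $J$ runs over the non-empty subsets of $\{0,\ldots,k\}$, ordered by reverse inclusion, and a subscript $J$ denotes the intersection over $j\in J$.

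\begin{lemma}\label{lem:exc}
Let $\mcY_0,\ldots,\mcY_k$ be ideals with join $\mcY$.
\begin{enumerate}
\item If $\mcY_0\cap\mcY_1=\{\emptyset\}$, then $\mcB_{\mcY_0}$ and $\mcB_{\mcY_1}$ are orthogonal.
\item If the ideals are $G$-invariant, then $\colim_JH(\mcB_{\mcY_J})\simeq H(\mcB_\mcY)$ for every $G$-theory $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_0\in\mcY_0$ and consider the ind-object $P:=\colim_{A\in\mcY_1}F_{A_0\cap A}$ of $\mcB_{\mcY_0\cap\mcY_1}$. For $A_1\in\mcY_1$ the functor $F_{A_1}$ is left Kan extended from the subsets of $A_1$. On these subsets $F_{A_0\cap A}\theta$ and $F_{A_0}\theta$ agree as soon as $\theta A_1\subseteq A$. By \eqref{eq:hom} the cofiber $P'$ of $P\to F_{A_0}$ is therefore right orthogonal to $\mcB_{\mcY_1}$. This gives (1).

It also shows that $P'$ computes the maps into $F_{A_0}$ on both sides of
\[\mcB_{\mcY_0}/\mcB_{\mcY_0\cap\mcY_1}\to\mcB_{\mcY_0\vee\mcY_1}/\mcB_{\mcY_1}.\]
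So this functor is fully faithful. Tame sets are open, so $F_{A_0\cup A_1}$ is the pushout of $F_{A_0}$ and $F_{A_1}$ along $F_{A_0\cap A_1}$. Hence the functor is an equivalence. This proves (2) for $k=1$. The general case follows by induction and distributivity.
\end{proof}

\begin{lemma}\label{lem:mv}
Let $\nu\colon\Lambda\to\bbN$ be a function and $Y^p:=\coprod_{\nu(\lambda)\geq p}Y_\lambda$. Let $\psi_0,\ldots,\psi_k\geq 0$ be slow invariant functions on $Y$ with $\min_j\psi_j=0$. Put $U_j:=\coprod_\lambda\{y\in Y_\lambda\mid\psi_j(y)<\nu(\lambda)\}$. Then for every $G$-theory $H$ the map
\[\colim_p\colim_JH(\mcB(Y^p,U\cap U_J))\to\colim_pH(\mcB(Y^p,U))\]
has a section which is natural in $U$.
\end{lemma}
\begin{proof}
Let $\mcY_j$ consist of the tame sets on which the function $\psi_j$ is bounded. By $(*)$ these are ideals for every $U$, and their join contains all tame sets. Write $\mcB_J$ for $\mcB_{\mcY_J}$. By Lemma~\ref{lem:exc} it suffices to show that
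\[\colim_p\mcB_J(Y^p,U\cap U_J)\to\colim_p\mcB_J(Y^p,U)\]
is an equivalence. Both sides have the same generators. Let $\psi_j\leq c$ on $A$ for all $j\in J$, and let $\theta_C^r\in\Theta(U)$. Put $C':=C\cap\{\psi_j\leq c+r\text{ for all }j\in J\}$. The $\psi_j$ are slow, so $F_A\theta_C^r=F_A\theta_{C'}^r$. For $p>c+r$ we have $C'\cap Y^p\subseteq U\cap U_J$. By \eqref{eq:hom} the two sides therefore have the same mapping spectra between generators.
\end{proof}

\begin{lemma}\label{lem:conf}
For every $R$ there is a finite set $B_R\subseteq G$ with the following property. Suppose that $\langle G_s\cap B_R\rangle\in\mcF$ for all $s\in S_\lambda$, and let $U\subseteq Y_\lambda$ be the preimage of an open $R$-confined subset of $\Lip(M_\lambda)$. Then $H(\mcB(Y_\lambda,U))=0$ for every $\mcF$-acyclic $G$-theory $H$.
\end{lemma}
\begin{proof}
Put $r:=2R+1$. Choose a compact $Q\subseteq\tM$ with $GQ=\tM$ and let $Q'$ be its closed $r$-neighborhood. Define $B_R:=\{g\in G\mid gQ'\cap Q'\neq\emptyset\}$.

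A \emph{leaf} is a class of the equivalence relation on $Y_\lambda$ generated by the orbit segments in $U$. Leaves are path connected. Two distinct points of a leaf flow within $U$ to a common point, so the image of a leaf in $M_\lambda$ has diameter at most $2R$. As $U$ and the maps $\sigma_t$ are open, the union of the leaves meeting an open set is open. For an open union of leaves $O$, the tame sets with closure in $O$ form an ideal $\mcY(O)$ by $(*)$. Again by $(*)$, the assignment $O\mapsto\mcY(O)$ takes finite unions to joins.

Let $\Gamma\subseteq M_\lambda$ be a maximal $1$-separated set. Lift each $v\in\Gamma$ to a point $(s_v,z_v)\in S_\lambda\times Q$ and let $D_v\subseteq\{s_v\}\times\tM$ be the open $r$-ball around it. Let $K_v$ be generated by the elements $g$ with $gD_v\cap D_v\neq\emptyset$. These lie in $G_{s_v}\cap B_R$. So $K_v\in\mcF$, and only finitely many groups $K_v$ occur. The preimage of the open $r$-ball around $v$ is $GD_v$. Sending $gD_v$ to $gK_v$ defines a locally constant equivariant map $GD_v\to G/K_v$.

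The number of points of $\Gamma$ in a ball of radius $2r$ is uniformly bounded. Hence we can partition $\Gamma$ into finitely many sets $\Gamma_0,\ldots,\Gamma_k$ such that the points of $\Gamma_j$ are more than $2r$ apart and have the same group $K_v=:K_j$. Let $O_j$ be the union of the leaves whose image meets the open unit ball around a point of $\Gamma_j$. The $O_j$ are open and invariant, and they cover $Y_\lambda$. The maps above define a locally constant equivariant map $O_j\to G/K_j$. Its fibers are unions of leaves. The fiber over $gK_j$ projects into $gK_jQ'$, so a bounded set meets only finitely many fibers.

Let $j\in J$ and restrict this map to $O_J$. By Lemma~\ref{lem:exc}(1) the category $\mcB_{\mcY(O_J)}$ is the direct sum of the categories belonging to the fibers. So it is induced from $K_j$, and $H$ vanishes on it. Now apply Lemma~\ref{lem:exc}(2).
\end{proof}

\section{Restriction to \texorpdfstring{$G$}{G}-sets}\label{sec:res}
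For a spectrum-valued $G$-theory $H$ and a $G$-set $S$ let $\res_S\colon\pi_*H(\one)\to\pi_*H(\one^S)$ be induced by the diagonal.

\begin{thm}\label{thm:res}
Let $G$ be any group, $H$ a spectrum-valued $\mcF$-acyclic $G$-theory and $x\in\pi_*H(\one)$. Then there is a finite set $B\subseteq G$ such that $\res_Sx=0$ for every $G$-set $S$ which satisfies $\langle G_s\cap B\rangle\in\mcF$ for all $s\in S$.
\end{thm}

For a $G$-space $X$ let $X\otimes\one\in\Cat_G$ be the colimit of the constant diagram $\one$ over the homotopy type of $X$. Evaluation on the slices $\{s\}\times\tM\times\mcW$ inverts the maps $F\to F\theta$ and sends the $F_A$ with $A$ tame to finite spectra. It thus defines $G$-functors $\mcB(Y,Y)\to\mcB(Y_\lambda,Y_\lambda)\to\one^{S_\lambda}$. We first construct a transfer.

\begin{lemma}\label{lem:transfer}
There is a $G$-functor $\tM\otimes\one\to\mcB(Y,Y)$ whose composite to $\one^{S_\lambda}$ is, for every $\lambda$, the projection $\tM\otimes\one\to\one$ followed by the diagonal.
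\end{lemma}
\begin{proof}
Let $P$ be the $G$-poset of small subsets of $\tM$. The small sets containing a given point form a cofiltered poset. By \cite[Theorem~A.3.1]{HA} the equivariant maps $|P|\leftarrow\operatorname{hocolim}_{V\in P}V\to\tM$ are therefore weak equivalences of underlying spaces. For $V\subseteq\tM$ put $A(V):=\coprod_\lambda S_\lambda\times V\times\mcW$. Then $V\mapsto F_{A(V)}$ is an equivariant functor $P\to\mcB(Y,Y)$. Its composite to $\one^{S_\lambda}$ is identified with the constant functor by the projections $V\times\mcW\to pt$. It remains to show that it inverts all arrows of $P$. For this it suffices to show that $F_{A(\{z_0\})}\to F_{A(V)}$ is invertible in $\mcQ(Y)$ whenever $z_0\in V$.

For $z\in V$ let $w_z\colon[0,1]\to\bbR^e$ be the velocity of the minimizing geodesic from $z_0$ to $z$. Define $f\colon A(V)\to A(\{z_0\})$ by $f(s,z,u):=(s,z_0,w_z*u)$, where $*$ denotes concatenation. Then $\sigma_1f$ is the identity. The homotopy $\sigma_tf$, $t\in[0,1]$, stays in $A(V)$. It preserves $A(\{z_0\})$ because $w_{z_0}=0$. With $\theta:=\theta_Y$, it moves every subset $X\subseteq A(V)$ within $\theta X$. So in
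\[F_{A(\{z_0\})}\to F_{A(V)}\xrightarrow{f}F_{A(\{z_0\})}\theta\to F_{A(V)}\theta\]
both composites of two consecutive maps are homotopic to the canonical maps, which are invertible in $\mcQ(Y)$. Hence all three maps are invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
We have $\one\simeq EG\otimes\one$, and $H$ preserves filtered colimits. So $x$ comes from the preimage in $EG$ of a finite subcomplex of $BG$. A finite complex is homotopy equivalent to a compact smooth manifold with boundary, which is a retract of its double. Hence there is a principal $G$-bundle $\tM\to M$ over a closed manifold such that $x$ lifts to $\pi_*H(\tM\otimes\one)$.

For $n,m\geq1$ let $R(n,m)$ be given by Proposition~\ref{prop:cover}. Suppose that the theorem fails for $x$. Then there are $G$-sets $S_{n,m}$ with $\res_{S_{n,m}}x\neq0$ and $\langle G_s\cap B_{R(n,m)}\rangle\in\mcF$ for all $s\in S_{n,m}$. Form $Y=\coprod_{n,m}Y_{n,m}$. Lemma~\ref{lem:transfer} gives a class $y\in\pi_*H(\mcB(Y,Y))$ which maps to $\res_{S_{n,m}}x$ for all $n,m$. In particular the restriction of $y$ to each $Y_{n,m}$ is non-zero.

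Pull back to $Y_{n,m}$ the functions which Proposition~\ref{prop:cover} provides for the parameters $n,m$ and the covering $M_{n,m}$. First apply Lemma~\ref{lem:mv} to $\psi_0,\psi_1$, with $\nu(n,m)=n$ and $U=Y$. We obtain an $n$ such that the restriction of $y$ to $Y':=\coprod_mY_{n,m}$ comes from a class
\[y'\in\pi_*\colim_JH(\mcB(Y',U_J)),\qquad U_i=\{\psi_i<n\}.\]
Fix this $n$. The number of functions $\chi_j$ does not depend on $m$. So we can apply Lemma~\ref{lem:mv} to them on $Y'$, with $\nu(n,m)=m$. By naturality the sections for the three sets $U=U_J$ are compatible. We obtain an $m$ such that the restriction of $y'$ to $Y_{n,m}$ comes from
\[\pi_*\colim_J\colim_{J'}H(\mcB(Y_{n,m},U_J\cap U'_{J'})),\qquad U'_j=\{\chi_j<m\}.\]
All terms of this colimit vanish by Proposition~\ref{prop:cover} and Lemma~\ref{lem:conf}. So $y$ restricts to zero on $Y_{n,m}$, a contradiction.
\end{proof}

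\begin{cor}\label{cor:orth}
Let $A$ and $H$ be $G$-theories with values in $\mcM$, and let $A$ be $\mcF$-acyclic. Then $\nat(A,H_S)=0$ for every $G$-set $S$ with stabilizers in $\mcF$.
\end{cor}
\begin{proof}
Let $c\in\mcM$ be compact and $\mcC$ a $G$-category. For the theory $\map(c,A(\mcC\otimes\one^S\otimes-))$ the map $\res_S$ is zero by Theorem~\ref{thm:res}. It also has a left inverse, given by the pointwise product $\one^S\otimes\one^S\to\one^S$. Hence $A(-\otimes\one^S)=0$.

The pointwise product $\one^S\otimes\one[S]\to\one[S]$ gives a left inverse to $H_S\to H_S(-\otimes\one^S)$. For any transformation $A\to H_S$, the composite with this split injection factors through $A(-\otimes\one^S)=0$ by naturality. So the transformation is null. The same applies to all shifts of $A$.
\end{proof}

\section{Lie groups}\label{sec:lie}
The aim of this section is the following result.

\begin{thm}\label{thm:fj}
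Every subgroup of a virtually connected Lie group is an FJ-group.
\end{thm}

A finite group $D$ is a \emph{Dress group} if there are primes $p,q$ and subgroups $P\unlhd C\unlhd D$ such that $P$ is a $p$-group, $C/P$ is cyclic and $D/C$ is a $q$-group. Its Sylow subgroups for all other primes are then cyclic. By Oliver \cite[Theorem~7]{Oli}, every finite group which is not a Dress group acts without a global fixed point on a finite contractible complex.

\begin{lemma}\label{lem:oliver}
Let $F$ be a finite quotient of $G$, let $H$ be a spectrum-valued $G$-theory and let $x\in\pi_*H(\one)$. If $\res_{F/D}x=0$ for all Dress subgroups $D\leq F$, then $x=0$.
\end{lemma}
\begin{proof}
We show by induction on $|D|$ that $\res_{F/D}x=0$ for all $D\leq F$. Suppose that $D$ is not a Dress group. Let $X$ be a finite contractible $D$-CW complex with $X^D=\emptyset$, and let $X_i$ be its set of $i$-cells. Tensoring with the suspension spectra of the fibers of $F\times_DX\to F/D$ is an equivariant endofunctor of $\one^{F/D}$ which is equivalent to the identity. By additivity for the skeletal filtration, the identity of $H(\one^{F/D})$ is the alternating sum of the maps given by pulling back to $F\times_DX_i$ and summing over the fibers. By induction each of these pullbacks kills $\res_{F/D}x$.
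\end{proof}

\begin{prop}\label{prop:three}
Let $G$ be finitely generated. Suppose that a normal subgroup $G_0$ of finite index is residually a finite $\ell$-group for three different primes $\ell$. Then $G$ is an FJ-group.
\end{prop}
\begin{proof}
If $G_0$ is free abelian, let $\mcF=\VCyc$. Otherwise let $\mcF$ be the family of virtually abelian subgroups. We claim that $\mcF$ generates. Let $W\leq G_0$ be a subgroup not in $\mcF$. It has rank at least two in the first case and is non-abelian in the second. So for each of the three primes it has non-cyclic image in some finite $\ell$-quotient of $G_0$.

Let $H$ be spectrum-valued and $\mcF$-acyclic, let $x\in\pi_*H(\one)$, and choose $B$ as in Theorem~\ref{thm:res}. There are finitely many groups $W=\langle B'\rangle\cap G_0$ with $B'\subseteq B$. For each of the three primes choose $N_\ell\leq G_0$, normal in $G$, such that $G_0/N_\ell$ is a finite $\ell$-group in which all those $W$ not belonging to $\mcF$ have non-cyclic image. Let $F:=G/\bigcap_\ell N_\ell$.

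Let $D\leq F$ be a Dress group and let $B'$ consist of the elements of $B$ which map to $D$. For one of the three primes the Sylow $\ell$-subgroups of $D$ are cyclic. The image of $W=\langle B'\rangle\cap G_0$ in $G_0/N_\ell$ is an $\ell$-group and a subquotient of $D$, so it is cyclic. Hence $W\in\mcF$, and therefore $\langle B'\rangle\in\mcF$. The same holds for all conjugates of $D$, so $\res_{F/D}x=0$. By Lemma~\ref{lem:oliver} we get $x=0$, which proves the claim.

The first case and Lemma~\ref{lem:inh}(2) show that all virtually abelian groups are FJ-groups. The proposition now follows from the second case and Lemma~\ref{lem:inh}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fj}]
A finitely generated subgroup of $GL_d(\bbR)$ satisfies the hypothesis of Proposition~\ref{prop:three}. We recall the argument, which is due to Platonov \cite{Pla}. The group lies in $GL_d(A)$ for a finitely generated ring $A\subseteq\bbR$. All but finitely many primes $\ell$ lie in a maximal ideal $\mathfrak m$ of $A$. The rings $A/\mathfrak m^i$ are finite of $\ell$-power order, and $\bigcap_i\mathfrak m^i=0$. So the kernel of reduction modulo $\mathfrak m$ has finite index and is residually a finite $\ell$-group. Now intersect three such kernels. By Lemma~\ref{lem:inh}(2) all subgroups of $GL_d(\bbR)$ are FJ-groups.

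Let $G$ be a subgroup of a virtually connected Lie group. As in \cite[Section~2]{KasLie} we use the adjoint representation $Ad\colon G\to GL_d(\bbR)$. The intersection $G'$ of $G$ with the identity component has finite index in $G$, and the kernel of $Ad|_{G'}$ is central in $G'$. A central extension of a cyclic group is abelian. So the preimages in $G$ of virtually cyclic subgroups of $Ad(G)$ are virtually abelian, and Lemma~\ref{lem:inh}(3) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
In this section $\Pi$ is a set of primes containing the critical primes of $\mcF$. It then also contains the critical primes of the restriction of $\mcF$ to any subgroup.

A finite $G$-set $S$ acts on every $G$-theory $H$ by tensoring with $\Sigma^\infty_+S$. This endomorphism factors through $H_S$. If the primes in $\Pi$ act invertibly on $H$, we obtain for every finite quotient $F$ of $G$ a ring homomorphism from the localized Burnside ring $\Omega(F)[\Pi^{-1}]$ to $\pi_0\nat(H,H)$. On $H\Ind_K$ an element acts through its restriction to $K$.

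Elements of $\Omega(F)[\Pi^{-1}]$ are determined by their marks, that is, by the numbers of points fixed by the subgroups of $F$. We use the following consequence of the description of the prime ideals of $\Omega(F)$ by Dress \cite{Dre}. If a family of subgroups of $F$ has all its critical primes in $\Pi$, then there is an idempotent in $\Omega(F)[\Pi^{-1}]$ whose mark is $1$ on the family and $0$ elsewhere. It is a linear combination of orbits with stabilizers in the family.

\begin{lemma}\label{lem:vc}
Let $G$ be virtually cyclic and let $H$ be a $G$-theory on which the primes in $\Pi$ act invertibly. Then $H_\mcF$ lies in the thick subcategory $\mcT$ generated by the theories $H'_S$, where $H'$ is any $G$-theory and $S$ any $G$-set with stabilizers in $\mcF$.
\end{lemma}
\begin{proof}
First let $G$ be finite and let $e$ be the idempotent of $\mcF$. The summand $eH$ is a retract of some $H_S$ with stabilizers in $\mcF$, and $(1-e)H$ is $\mcF$-acyclic. So $H_\mcF\simeq eH\in\mcT$.

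Now let $G$ be infinite. We construct a map $H^1\to H$ such that $H^1$ is a retract of some $H_S$ with stabilizers in $\mcF$, and such that the cofiber $H^2$ satisfies $H^2\Ind_K=0$ for all infinite $K\in\mcF$. If $\mcF$ has no infinite member, take $H^1=0$. Otherwise $\mcF$ contains a descending sequence of normal subgroups $N_1\geq N_2\geq\ldots$ of finite index which is cofinal among the subgroups of finite index. Let $e_j$ be the idempotent of the family $\{K/N_j\mid N_j\leq K\in\mcF\}$ of $G/N_j$, and let $e_0=0$. Comparing marks gives $e_je_{j+1}=e_j$. Put
\[H^1:=\bigoplus_{j\geq1}(e_j-e_{j-1})H.\]
Each summand is a retract of some $H_{S_j}$ with stabilizers in $\mcF$. So $H^1$ is a retract of $H_S$ for $S=\coprod_jS_j$. An infinite $K\in\mcF$ has finite index, so $e_j$ restricts to $1$ on $K$ for large $j$. Hence $H^2\Ind_K=0$.

We have $H^1_\mcF\simeq H^1\in\mcT$. The group $G$ acts properly and cocompactly by isometries on $\bbR$. The map $H^2_{G/K\times\bbR}\to H^2_{G/K}$ is an equivalence for all $K\in\mcF$. Indeed, $\bbR$ is $K$-contractible if $K$ is finite, and otherwise both sides vanish. So $H^2_\mcF\simeq H^2_{E_\mcF G\times\bbR}$. This is a finite colimit of theories
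\[H^2_{E_\mcF G\times G/K}\simeq(H^2\Ind_K)_{\mcF\cap K}\Res_K\]
with $K$ finite. By the finite case each of them is a retract of some $H^2_{G\times_KS}$ with stabilizers in $\mcF$. Thus $H^2_\mcF$, and with it $H_\mcF$, lies in $\mcT$.
\end{proof}

\begin{prop}\label{prop:split}
Let $G$ be an FJ-group and let $H$ be a $G$-theory on which the primes in $\Pi$ act invertibly. Then $\nat(A,H_\mcF)=0$ for every $\mcF$-acyclic $A$. Consequently $H_\mcF\to H$ has a left inverse, which is unique up to contractible choice.
\end{prop}
\begin{proof}
Since $G$ is an FJ-group, $A\simeq A_\VCyc$ is a colimit of theories $A\Ind_V\Res_V$ with $V$ virtually cyclic. The adjunction between $\Ind_V$ and $\Res_V$ and \eqref{eq:ind} give
\[\nat(A\Ind_V\Res_V,H_\mcF)\simeq\nat\big(A\Ind_V,(H\Ind_V)_{\mcF\cap V}\big).\]
The $V$-theory $A\Ind_V$ is $(\mcF\cap V)$-acyclic. So the right hand side vanishes by Lemma~\ref{lem:vc} and Corollary~\ref{cor:orth}. Taking for $A$ the cofiber of $H_\mcF\to H$, we see that $\nat(H,H_\mcF)\to\nat(H_\mcF,H_\mcF)$ is an equivalence.
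\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite{BGT} we can write $E\simeq\overline E\circ\mathcal U$, where $\mathcal U\colon\Cat\to\mathrm{Mot}$ is the universal finitary localizing invariant and $\overline E$ preserves colimits. By Efimov \cite{Efi} the category $\mathrm{Mot}$ is dualizable. That is, its identity factors by colimit-preserving functors as $\mathrm{Mot}\xrightarrow{i}\mcM\xrightarrow{r}\mathrm{Mot}$ with $\mcM$ compactly generated and stable. Theorem~\ref{thm:fj} and Proposition~\ref{prop:split} give a left inverse to $H_\mcF\to H$ for the $G$-theory $H(\mcC):=i\,\mathcal U(\mcC_{hG})[\Pi^{-1}]$. Now apply $\overline E\circ r$.
\end{proof}

For spectrum-valued $E$, such as $K$-theory, Proposition~\ref{prop:split} applies directly and \cite{Efi} is not needed.

\section{Necessity of the critical primes}\label{sec:sharp}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
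By inducing the coefficients from $C$ to $G$ and using \eqref{eq:ind}, we may assume that $G=C=\langle t\rangle$. Then $\mcF$ consists of proper subgroups and contains the subgroup $C':=\langle t^p\rangle$ of index $p$. Suppose that $\alpha_\mcF$ is $p$-locally injective in all degrees for every ring with $C$-action.

Let $R$ be a ring with trivial action and $R':=\prod_{C/C'}R$. Write $M_\infty$ for finite matrices, and $\Gamma R$ for the ring of $\bbN\times\bbN$-matrices over $R$ with finitely many non-zero entries in each row and column. Consider the ring with $C$-action
\[R'':=\Gamma R+M_\infty R'\subseteq\Gamma R'.\]
The ideals $M_\infty R\subseteq\Gamma R$ and $M_\infty R'\subseteq R''$ have invariant local units and the same quotient ring, and $\bbK_{\Gamma R}$ vanishes by an Eilenberg swindle. Comparing the two localization sequences gives a cofiber sequence $\bbK_R\to\bbK_{R'}\to\bbK_{R''}$ of spectra over the orbit category.

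Let $\Phi$ denote the cofiber of $\alpha_\mcF$. Then $\Phi(R')=0$, since $R'$ is induced from $C'$. So $\Phi(R'')\simeq\Sigma\Phi(R)$. By our assumption $K_{n+1}(R''\rtimes C)\to\pi_{n+1}\Phi(R'')\cong\pi_n\Phi(R)$ is $p$-locally surjective. This map factors through the kernel of $K_n(R[C])\to K_n(R'\rtimes C)\cong K_n(R[C'])$, which is the transfer. We conclude:
\begin{itemize}
\item[$(**)$] $K_n(R[C])_{(p)}$ is the sum of the image of $\alpha_\mcF$ and the kernel of the transfer to $C'$.
\end{itemize}
We contradict $(**)$ by constructing a non-zero homomorphism from $K_n(R[C])$ to a field of characteristic $p$ which vanishes on both subgroups.

If $C$ is finite, take $R=\bbC$ and $n=0$. Send a virtual character $\chi$ to $\chi(t)$ modulo a prime above $p$. The trivial character maps to $1$. As the negative $K$-groups vanish, the image of $\alpha_\mcF$ is generated by characters induced from proper subgroups, and these are zero at $t$. The kernel of the transfer is killed because $\chi(t)^p\equiv\chi(t^p)$.

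If $C$ is infinite, take $R=\bbF_p[x]/(x^{p+1})$ and $n=1$. The determinant of a class in $K_1(R[C])$ has the form $u=u_0(1+xw+\ldots)$ with $u_0,w\in\bbF_p[C]$. Send the class to the coefficient of $t$ in $w$. This is a homomorphism, and $1+xt$ maps to $1$. The determinant of the transfer is the norm of $u$. In characteristic $p$ this norm is $u^p=u_0^p(1+x^pw^p)$. So $w=0$ on the kernel of the transfer. Finally, $\bbK_R$ is the sum of $\bbK_{\bbF_p}$ and a relative term. The homotopy groups of the relative term vanish in degrees $\leq0$, because $x$ is nilpotent. Hence the image of $\alpha_\mcF$ in degree $1$ is generated by classes coming from $K_1(\bbF_p[C])$ and from the groups $K_1(R[K])$ with $K\in\mcF$. For all of these the coefficient of $t$ in $w$ is zero.
\end{proof}

\begin{thebibliography}{BCKW}
\bibitem[AS]{AS} N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, fourth ed., Wiley, 2016.
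\bibitem[Bar]{Bar} A.~Bartels, \emph{On the domain of the assembly map in algebraic $K$-theory}, Algebr. Geom. Topol. \textbf{3} (2003), 1037--1050.
\bibitem[BL]{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. \textbf{175} (2012), 631--689.
\bibitem[BR]{BR} A.~Bartels and H.~Reich, \emph{Coefficients for the Farrell--Jones conjecture}, Adv. Math. \textbf{209} (2007), 337--362.
\bibitem[BGT]{BGT} A.~J. Blumberg, D.~Gepner and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013), 733--838.
\bibitem[BCKW]{BCKW} U.~Bunke, D.-C. Cisinski, D.~Kasprowski and C.~Winges, \emph{Controlled objects in left-exact $\infty$-categories and the Novikov conjecture}, arXiv:1911.02338.
\bibitem[BD]{BD} U.~Bunke and B.~D\"unzinger, \emph{Motivic Dirac and dual Dirac maps for groups acting on trees}, arXiv:2612.41047.
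\bibitem[BEKW]{BEKW} U.~Bunke, A.~Engel, D.~Kasprowski and C.~Winges, \emph{Injectivity results for coarse homology theories}, arXiv:1809.11079.
\bibitem[BKW]{BKW} U.~Bunke, D.~Kasprowski and C.~Winges, \emph{On the Farrell--Jones conjecture for localising invariants}, arXiv:2111.02490.
\bibitem[CK]{CK} F.~Colonius and W.~Kliemann, \emph{The dynamics of control}, Birkh\"auser, 2000.
\bibitem[DL]{DL} J.~F. Davis and W.~L\"uck, \emph{Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory}, $K$-Theory \textbf{15} (1998), 201--252.
\bibitem[Dre]{Dre} A.~Dress, \emph{A characterisation of solvable groups}, Math. Z. \textbf{110} (1969), 213--217.
\bibitem[Efi]{Efi} A.~I. Efimov, \emph{Rigidity of the category of localizing motives}, arXiv:2510.17010.
\bibitem[EN]{EN} M.~Elkin and O.~Neiman, \emph{Efficient algorithms for constructing very sparse spanners and emulators}, arXiv:1607.08337.
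\bibitem[FH]{FH} F.~T. Farrell and W.~C. Hsiang, \emph{The topological-Euclidean space form problem}, Invent. Math. \textbf{45} (1978), 181--192.
\bibitem[FJ]{FJ} F.~T. Farrell and L.~E. Jones, \emph{$K$-theory and dynamics. I}, Ann. of Math. \textbf{124} (1986), 531--569.
\bibitem[Kas1]{KasLie} D.~Kasprowski, \emph{On the $K$-theory of subgroups of virtually connected Lie groups}, arXiv:1409.3452.
\bibitem[Kas2]{KasLin} D.~Kasprowski, \emph{On the $K$-theory of linear groups}, arXiv:1502.02240.
\bibitem[Lin]{Lin} E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES \textbf{89} (1999), 227--262.
\bibitem[LS]{LS} W.~L\"uck and W.~Steimle, \emph{Splitting the relative assembly map, Nil-terms and involutions}, arXiv:1501.02602.
\bibitem[Lur]{HA} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem[MPX]{MPX} G.~L. Miller, R.~Peng and S.~C. Xu, \emph{Parallel graph decompositions using random shifts}, arXiv:1307.3692.
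\bibitem[Oli]{Oli} R.~Oliver, \emph{Fixed-point sets of group actions on finite acyclic complexes}, Comment. Math. Helv. \textbf{50} (1975), 155--177.
\bibitem[Ope]{OAI} OpenAI, \emph{The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture}, preprint, 2026, github.com/openai/math.
\bibitem[Pap]{Pap} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020), 574--587.
\bibitem[Pla]{Pla} V.~P. Platonov, \emph{A certain problem for finitely generated groups}, Dokl. Akad. Nauk BSSR \textbf{12} (1968), 492--494.
\bibitem[RTY]{RTY} D.~A. Ramras, R.~Tessera and G.~Yu, \emph{Finite decomposition complexity and the integral Novikov conjecture for higher algebraic $K$-theory}, arXiv:1111.7022.
\bibitem[Win]{Win} C.~Winges, \emph{On the transfer reducibility of certain Farrell--Hsiang groups}, Algebr. Geom. Topol. \textbf{15} (2015), no.~5.
\end{thebibliography}
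\end{document}
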